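\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathcal E}
\newcommand{\LINH}{\mathsf{LINH}}
\newcommand{\LINSP}{\mathsf{LINSPACE}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\End}{\mathrm{end}}
\newcommand{\rt}{{\rightarrow}}
\newcommand{\lt}{{\leftarrow}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A parameterized iteration problem, permutation programs\\
and the small Grzegorczyk classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Grzegorczyk classes $\E^0$ and $\E^1$ contain the same
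relations. This answers a question that goes back to 1953. We view a recursion
with values below $K\cdot n$ as a parameterized problem, and move the parameter
$K$ from the bound on the values into the exponent of the number of steps. The
combinatorial core is a width reduction for branching programs: width $W$ and
length $T$ can be simulated by a permutation program of width
$6\lceil W/K\rceil$ and length $(2TW)^{O(\log 2K)}$. The results are
unconditional. Whether $\E^1$ and $\E^2$ contain the same relations remains open.
\end{abstract}

\section{Introduction}

\subsection{The small Grzegorczyk classes}
Grzegorczyk's class $\E^0$ is generated from zero, successor and projections by
composition and limited recursion~\cite{grz}. The class $\E^1$ has addition as a
further initial function, and $\E^2$ has addition and multiplication. These three
classes differ simply because their members grow at different rates. Growth says
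nothing about the classes $\E^i_*$ of \emph{relations} with characteristic
function in $\E^i$. They lie between the linear time hierarchy and linear
space~\cite{wrathall,ritchie}:
\[
\LINH=\Delta_0\ \subseteq\ \E^0_*\ \subseteq\ \E^1_*\ \subseteq\ \E^2_*=\LINSP .
\]
Whether the inclusions $\E^0_*\subseteq\E^1_*$ and $\E^1_*\subseteq\E^2_*$ are
strict is a problem that goes back to~\cite{grz}; see
\cite{rose,em,clotesurvey,kb} for accounts.

Bel'tyukov~\cite{bel} described the classes by stack register machines and proved
that $\E^1_*=\E^2_*$ implies $\E^0_*=\E^2_*$. Kuty{\l}owski~\cite{kut} studied
the subclasses in which the step function of a recursion may not read the
counter. Clote~\cite{clote} treated recursions whose values are bounded by a
constant, and derived from Barrington's theorem that all sufficiently large
constants give the same class. To our knowledge, no two of
$\E^0_*,\E^1_*,\E^2_*$ were known to be equal or to be different.

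We settle the question for the first inclusion.

\begin{theo}\label{thm:main}
$\E^0_*=\E^1_*$.
\end{theo}

It follows that growth is the only difference between the two classes of
functions.

\begin{cor}\label{cor:functions}
A function $f(x_1,\ldots,x_r)$ in $\E^1$ belongs to $\E^0$ if and only if there
are $i$ and $c$ such that $f(\bar x)\le x_i+c$ for all $\bar x$.
\end{cor}

\subsection{A parameterized iteration problem}
Our approach resembles the method of Chen, M\"uller and Yokoyama~\cite{cmy}. They
study classes around $\LINH$ through \emph{almost tally} problems. An instance
consists of a number $n$ in unary and a short string, the parameter, and only
those $n$ matter that are large compared with the parameter. For such $n$ they
absorb the parameter into a power $n^d$. This is free of charge, because
arithmetic on $[n^d]$ can be interpreted in arithmetic on
$[n]:=\{0,\ldots,n-1\}$.

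A recursion in $\E^1$ on arguments below $n$ gives rise to a problem of this
kind, where the maps $f_t$ come from a fixed definition:
\begin{center}
\fbox{\parbox{13.5cm}{$p$-\textsc{Iter}\\[0.5ex]
\hspace*{1em}\begin{tabular}{rp{10cm}}
\textit{Instance:}& $n,K\in\N$ in unary, determining maps
$f_0,\ldots,f_{Kn-1}$ from $[Kn]$ to $[Kn]$, and $z,u\in[Kn]$.\\
\textit{Parameter:}& $K$.\\
\textit{Problem:}& Does applying $f_0,f_1,\ldots$ in turn take $z$ to $u$?
\end{tabular}}}
\end{center}
In $\E^0$, the interpretation of $[n^d]$ in $[n]$ can be used for quantified
variables and for loop counters, since these can be split into digits. It cannot
be used for the value carried through a recursion, which has to fit into a single
number of size $n$. So the task is to move the parameter from the values to the
number of steps. There it can be absorbed even if it ends up in the exponent.

We state the trade-off for (oblivious) \emph{branching programs}. Such a program
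of width $W$ and length $T$ has a start state in $[W]$, a set of accepting
states, and $T$ steps. Each step names an input bit and gives two maps
$[W]\to[W]$, one for each value of the bit. It is a \emph{permutation program}
if all these maps are bijections.

\begin{theo}\label{thm:width}
Let $W\ge2$ and $1\le K\le W$. A Boolean function computed by a branching program
of width $W$ and length $T\ge1$ is also computed by a permutation program of
width $6\lceil W/K\rceil$ and length $(2TW)^{O(\log 2K)}$.
\end{theo}

The constant in the exponent is absolute. The case $K=W$ is, up to the value of
the width, a consequence of Barrington's theorem~\cite{barrington}. We need the
opposite case, where $K$ is constant and $W$ is large.

\subsection{Reversibility}
Theorem~\ref{thm:width} is proved by way of formulas whose values are partial
injections. There are two steps.

The first turns a formula of logarithmic depth into a short permutation program
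and shrinks the domain by the factor $K$. It uses Barrington's commutators. As in
the work of Ben-Or and Cleve~\cite{bc} and in catalytic
computation~\cite{catalytic}, all levels of the recursion share one workspace
and restore it after use.

The second step finds a formula of logarithmic depth for an iteration of maps
that need not be injective. We walk around the tree of computations, a device of
Sipser~\cite{sipser} and of Lange, McKenzie and Tapp~\cite{lmt}. This walk is
reversible, but it moves back and forth in time and can cross one moment up to
$2W$ times. Plain divide and conquer therefore gives depth $\log T\cdot\log W$,
which is too much. We give each recursive call a budget for the length of the
walks it must handle, and place calls with large budgets near the root of the
formula. Budgets of a related kind occur in Parys's algorithm for parity
games~\cite{parys}.

\subsection{Outline}
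Section~\ref{sec:prelim} collects the known facts we use and sets up the
interpretation of $[n^d]$ in $[n]$ for $\E^0$. Sections~\ref{sec:programs}
and~\ref{sec:formulas} carry out the two steps just described and prove
Theorem~\ref{thm:width}. Section~\ref{sec:main} checks that the construction is
uniform and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:functions}.
Section~\ref{sec:concl} discusses the role of the parameter and the remaining
inclusion.

\section{Preliminaries}\label{sec:prelim}

\subsection{Function classes}
A function $f$ is obtained from $g,h,j$ by \emph{limited recursion} if, for all
$t$ and $\bar x$,
\[
f(0,\bar x)=g(\bar x),\qquad
f(t+1,\bar x)=h(t,f(t,\bar x),\bar x),\qquad
f(t,\bar x)\le j(t,\bar x).
\]
The class $\E^0$ is the least class that contains zero, successor and the
projections and is closed under composition and limited recursion. The class
$\E^1$ is defined likewise, with $x+y$ as an additional initial function. A
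relation on $\N$ is $\Delta_0$ if it is definable from $+,\times,0,1,<$ with
quantifiers bounded by polynomials. The following facts are
classical~\cite{grz,rose,em}.

\begin{prop}\label{prop:facts}\
\begin{enumerate}\itemsep=0pt
\item[(i)] Every $f\in\E^0$ is bounded by $x_i+c$ for some $i,c$. Every
$f\in\E^1$ is bounded by $c\cdot(\max\bar x+1)$ for some $c$.
\item[(ii)] $\E^0_*$ is closed under Boolean operations, quantifiers
$\exists y{\le}z$, and substitution of functions from $\E^0$.
\item[(iii)] If $R\in\E^0_*$, then $\E^0$ contains the function that maps
$(z,\bar x)$ to the least $y\le z$ with $R(y,\bar x)$, and to $0$ if there is
none.
\item[(iv)] Every $\Delta_0$ relation is in $\E^0_*$.
\end{enumerate}
\end{prop}

In (iv), polynomial bounds are reduced to variable bounds by the folklore
interpretation of $[n^d]$ in $[n]$; see \cite[Lemmas 2.9 and 4.1]{cmy}. We use
one more known result.

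\begin{theo}[Nepomnja\v s\v ci\u\i~\cite{nep}]\label{thm:nep}
A relation on $\N$ that is decidable in logarithmic space, with arguments written
in binary, is $\Delta_0$.
\end{theo}

\subsection{Interpreting $[n^d]$ in $[n]$}
We consider relations with a distinguished first argument $n$, and write the
other arguments in base $n$. For $\bar a\in[n]^d$ let
$(\bar a)_n:=\sum_{j<d}a_jn^j$.

\begin{defn}
A relation $R\subseteq\N^{1+r}$ is \emph{admissible} if for every $d\ge1$ the
relation
\[
R^{(d)}:=\big\{(n,\bar a_1,\ldots,\bar a_r)\mid n\ge2,\ \bar a_i\in[n]^d,\
R\big(n,(\bar a_1)_n,\ldots,(\bar a_r)_n\big)\big\}
\]
is in $\E^0_*$.
\end{defn}

A family of maps $g_{n,\bar p,t}$ is admissible if the relation
$g_{n,\bar p,t}(y)=y'$ in the variables $n,\bar p,t,y,y'$ is admissible. Here
$\bar p$ is a tuple of side arguments. The \emph{$k$-iterate} of the family
consists of the maps, indexed by $n$ and $\bar p$, that apply $g_{n,\bar p,t}$
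for $t=0,1,\ldots,n^k-1$ in turn.

\begin{lem}\label{lem:adm}\
\begin{enumerate}\itemsep=0pt
\item[(i)] Every $\Delta_0$ relation is admissible.
\item[(ii)] A relation defined from admissible relations, all with the same first
argument $n$, by Boolean operations and quantifiers $\exists x{<}n^k$ is
admissible.
\item[(iii)] A relation that agrees with an admissible one for all but finitely
many $n$ is admissible.
\item[(iv)] The $k$-iterate of an admissible family of maps $[n]\to[n]$ is
admissible, for every $k\ge 1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $R$ is $\Delta_0$, then so is $R^{(d)}$. For (ii), pad the digit tuples
with zeros and replace $\exists x{<}n^k$ by $k$ quantifiers over digits. In
(iii), each $R^{(d)}$ changes on a finite set only.

(iv) Fix $d$, and let $\bar a$ stand for the $d$-digit representations of the
side arguments. By Proposition~\ref{prop:facts}~(iii) there is a function
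$g_0(n,\bar a,t_{k-1},\ldots,t_0,y)\le n$ in $\E^0$ that computes
$g_{n,\bar p,t}(y)$ from $y<n$ and the digits of $\bar p$ and $t$. For $j<k$ let
$\bar t$ stand for $t_{k-1},\ldots,t_{j+1}$, and put
\begin{align*}
G_j(0,n,\bar a,\bar t,y)&:=\min(y,n),\\
G_j(u+1,n,\bar a,\bar t,y)&:=g_j\big(n,\bar a,\bar t,u,G_j(u,n,\bar a,\bar t,y)\big),\\
g_{j+1}(n,\bar a,\bar t,y)&:=G_j(n,n,\bar a,\bar t,y).
\end{align*}
Each recursion is limited by $n$, so $g_k\in\E^0$. This function computes the
$k$-iterate.
\end{proof}

Our goal is to prove (iv) for maps $[Kn]\to[Kn]$.

\subsection{Partial injections}
A \emph{partial injection} on a finite set $X$ is an injective map from a subset
of $X$ to $X$. We identify it with its set of pairs. \emph{All products of maps
are read from left to right}, so $\alpha\beta$ means first $\alpha$, then
$\beta$. We use four operations:
\begin{itemize}\itemsep=0pt
\item[--] the product $\alpha\beta$;
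\item[--] the inverse $\alpha^{-1}$;
\item[--] the complement $\neg\alpha$, which is the identity on
$X\setminus\dom(\alpha)$;
\item[--] the disjoint union $\alpha\sqcup\beta$, which is defined if $\alpha$
and $\beta$ have disjoint domains and disjoint ranges.
\end{itemize}
A \emph{formula over $X$} is a finite tree whose leaves are partial injections on
$X$ and whose inner nodes are these operations, such that all its disjoint unions
are defined. Its \emph{depth} is the largest number of edges on a branch. If
$\alpha\cup\beta$ is a partial injection, then
\begin{equation}\label{eq:union}
\alpha\cup\beta=\alpha\sqcup\big((\neg\alpha)\beta\big).
\end{equation}
So we may use such unions in formulas as well.

\section{From formulas to permutation programs}\label{sec:programs}

In this section we evaluate a formula over $[L]\times Y$ by a product of
permutations of a set of size $6|Y|$. Only the number of factors depends on $L$.

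\subsection{Six tracks}
Let $C:=\{1,\ldots,6\}$, and call $\{i\}\times Y$ \emph{track $i$} of
$C\times Y$. Let $\alpha$ be a partial injection on $Y$ and $S\subseteq C$. Each
pair $(y,y')\in\alpha$ determines a set of six points, one on each track:
\[
(i,y)\ \text{ for } i\in S,\qquad (i,y')\ \text{ for } i\in C\setminus S.
\]
Different pairs determine disjoint sets. For an even permutation $\pi$ of $C$ let
\[
\alpha[S,\pi]
\]
be the permutation of $C\times Y$ that, within each of these sets, sends the
point on track $i$ to the point on track $\pi(i)$. It fixes all other points. The
map $\pi\mapsto\alpha[S,\pi]$ is a group homomorphism. We recover $\alpha$ by
\begin{equation}\label{eq:read}
(y,y')\in\alpha\iff \alpha[\{1\},(1\,2\,3)]\text{ maps }(1,y)\text{ to }(2,y').
\end{equation}

\begin{lem}\label{lem:tracks}
Let $\gamma$ be one of $\alpha^{-1}$, $\neg\alpha$, $\alpha\sqcup\beta$,
$\alpha\beta$. Then $\gamma[S,\pi]$ is a product of permutations of the forms
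$\alpha[S',\pi']$, $\beta[S',\pi']$ and $\id[S',\pi']$. The word that describes
this product depends only on the operation, $S$ and $\pi$.
\end{lem}

\begin{proof}
The first three operations are handled by
\begin{align*}
\alpha^{-1}[S,\pi]&=\alpha[C\setminus S,\pi],\\
(\neg\alpha)[S,\pi]&=\id[C,\pi]\;\alpha[C,\pi^{-1}],\\
(\alpha\sqcup\beta)[S,\pi]&=\alpha[S,\pi]\;\beta[S,\pi].
\end{align*}
Let $\gamma=\alpha\beta$. The $3$-cycles generate the even permutations, so we
can assume $\pi=(i\,j\,k)$. Then $\gamma[S,\pi]$ depends on $S$ only through
$S\cap\{i,j,k\}$.

\smallskip\noindent\emph{Case 1: exactly one of $i,j,k$ is in $S$.}
Rotating the cycle, assume it is $i$. Let $m,p,q$ be the three other elements of
$C$, and put
\[
\sigma:=\alpha[\{i,p\},(m\,i\,p)],\qquad \theta_j:=\beta[\{m\},(m\,j\,q)].
\]
For each $(y,z)\in\alpha$, the permutation $\sigma$ has the cycle
$(m,z)\to(i,y)\to(p,y)\to(m,z)$. For each $(z,y')\in\beta$, the permutation
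$\theta_j$ has the cycle $(m,z)\to(j,y')\to(q,y')\to(m,z)$. Two such cycles meet
only if they have the same $z$, and then only in $(m,z)$. Consider
\[
\kappa_j:=\sigma^{-1}\theta_j^{-1}\sigma\theta_j .
\]
It is trivial on a cycle that meets no other. In the symmetric group on $C$ we
have
\[
(m\,i\,p)^{-1}(m\,j\,q)^{-1}(m\,i\,p)(m\,j\,q)=(m\,j\,i).
\]
Hence the nontrivial cycles of $\kappa_j$ are $(m,z)\to(j,y')\to(i,y)\to(m,z)$,
one for each triple with $(y,z)\in\alpha$ and $(z,y')\in\beta$. Define
$\kappa_k$ in the same way with $k$ in place of $j$. Since
$(m\,j\,i)^{-1}(m\,k\,i)=(i\,j\,k)$, we get
$\kappa_j^{-1}\kappa_k=\gamma[S,\pi]$.

\smallskip\noindent\emph{Case 2: exactly two of $i,j,k$ are in $S$.}
We have $\gamma[S,\pi]=(\beta^{-1}\alpha^{-1})[C\setminus S,\pi]$. Apply Case 1
and the identity for inverses.

\smallskip\noindent\emph{Case 3: all or none of $i,j,k$ are in $S$.}
Choose $l\notin\{i,j,k\}$. We can assume that $l\in S$ if and only if
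$i\notin S$. Then $(i\,j\,k)=(i\,j\,l)(l\,k\,i)$, and both factors fall under
Case 1 or Case 2.
\end{proof}

\subsection{Blocks}
Now let $X=[L]\times Y$. For a partial injection $\alpha$ on $X$ and
$a,b\in[L]$, the \emph{block}
\[
\alpha_{ab}:=\{(y,y')\mid \alpha(a,y)=(b,y')\}
\]
is a partial injection on $Y$. A \emph{selector} is a tuple $s=(a,b,S,\pi)$, and
we put $\alpha\langle s\rangle:=\alpha_{ab}[S,\pi]$.

\begin{prop}\label{prop:program}
For every $L$ there is a power of two $\ell=(2L)^{O(1)}$ with the following
property. If $\gamma$ is the value of a formula over $[L]\times Y$ of depth at
most $D$, and $s$ is a selector, then $\gamma\langle s\rangle$ is a product of
$\ell^D$ permutations of $C\times Y$. Each factor has the form
$\lambda\langle s'\rangle$, where $\lambda$ is a leaf of the formula or the
identity.
\end{prop}

\begin{proof}
Blocks obey the following rules:
\begin{align*}
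(\alpha^{-1})_{ab}&=(\alpha_{ba})^{-1},&
(\alpha\sqcup\beta)_{ab}&=\alpha_{ab}\sqcup\beta_{ab},\\
(\alpha\beta)_{ab}&=\bigsqcup_{c<L}\alpha_{ac}\beta_{cb},&
(\neg\alpha)_{ab}&=\begin{cases}\prod_{c<L}\neg(\alpha_{ac})&\text{if }a=b,\\
\neg\id&\text{otherwise.}\end{cases}
\end{align*}
The terms $\alpha_{ac}\beta_{cb}$ have disjoint domains because $\alpha$ is a
function, and disjoint ranges because $\beta$ is injective. Each right-hand side
can be written with depth $O(\log 2L)$. Apply Lemma~\ref{lem:tracks} to each of
its nodes. For every operation and every selector $s$ this gives a fixed word of
length $(2L)^{O(1)}$, which expresses the permutation $\langle s\rangle$ of the
result by permutations $\langle s'\rangle$ of the operands and of the identity.
Pad all these words with trivial permutations to a common length $\ell$ that is a
power of two. Now substitute the words recursively.

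For later use we describe the factor with index $t<\ell^D$. Write $t$ with $D$
digits in base $\ell$ and read them from the most significant one on. Start at
the root with the selector $s$. Each digit picks a letter in the word for the
current operation and selector. This letter names a child, or the identity,
together with a new selector. Suppose we arrive at a leaf or the identity, say
$\lambda$, with selector $s'$. Then the factor is $\lambda\langle s'\rangle$ if
all unread digits are $0$, and it is trivial otherwise.
\end{proof}

\section{From iterations to formulas}\label{sec:formulas}

In this section we express an iteration of arbitrary maps by a formula of
logarithmic depth, and prove Theorem~\ref{thm:width}.

\subsection{Ends of paths}
View a partial injection $\alpha$ on $X$ as a directed graph. A \emph{maximal
$\alpha$-path} is a path $x_0,\ldots,x_j$ with $j\ge0$,
$x_0\notin\ran(\alpha)$ and $x_j\notin\dom(\alpha)$. Its \emph{end pair} is
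$(x_0,x_j)$. Every point outside $\ran(\alpha)$ starts a maximal path, and
different maximal paths are disjoint. So the set $\End(\alpha)$ of all end pairs
is a partial injection. Let $\End_r(\alpha)$ consist of the end pairs of the
maximal paths with fewer than $2^r$ edges.

\begin{lem}\label{lem:end}
For $r\ge1$, $\End_r(\alpha)$ is the value of a formula of depth $O(r)$ all of
whose leaves are $\alpha$.
\end{lem}

\begin{proof}
Repeated squaring gives $\alpha^{2^i}$ with depth $i$. Put
\begin{equation}\label{eq:A}
A_r:=\neg(\alpha^{-1}),\qquad
A_i:=A_{i+1}\,\alpha^{2^i}\ \sqcup\ A_{i+1}\,\neg(\alpha^{2^i})\quad\text{for }i<r.
\end{equation}
By downward induction on $i$, the domain of $A_i$ is the set of first points of
maximal paths, and $A_i$ advances the first point of a path with $j$ edges by
\[
\min\big\{2^i\lfloor j/2^i\rfloor,\ 2^r-2^i\big\}
\]
edges. The two operands in \eqref{eq:A} have disjoint domains. Their ranges are
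disjoint too, because different first points stay on different paths. Hence
$\End_r(\alpha)=A_0\,\neg\alpha$, and the depth is $O(r)$.
\end{proof}

The next lemma finds the ends of $\alpha$-paths when most edges lie in a subset
$\beta$ that has already been dealt with.

\begin{lem}\label{lem:contract}
Let $\beta\subseteq\alpha$ be partial injections, let
$\varepsilon\subseteq\End(\beta)$, and put
\begin{equation}\label{eq:Phi}
\Phi_r(\alpha,\varepsilon):=\neg(\alpha^{-1})\;\End_r(\varepsilon\alpha)\;
\varepsilon\;\neg\alpha .
\end{equation}
\begin{enumerate}\itemsep=0pt
\item[(i)] $\Phi_r(\alpha,\varepsilon)\subseteq\End(\alpha)$.
\item[(ii)] Let $P$ be a maximal $\alpha$-path with fewer than $2^r$ edges
outside $\beta$. If $\varepsilon$ contains the end pair of every maximal
$\beta$-path inside $P$, then $\Phi_r(\alpha,\varepsilon)$ contains the end pair
of $P$.
\end{enumerate}
\end{lem}

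\begin{proof}
(i) Both $\varepsilon$ and $\alpha$ move a point forward along $\alpha$, by zero
or more edges. The outer factors in \eqref{eq:Phi} ensure that we start outside
$\ran(\alpha)$ and finish outside $\dom(\alpha)$.

(ii) Removing the $j<2^r$ edges outside $\beta$ cuts $P$ into maximal
$\beta$-paths with end pairs $(u_0,v_0),\ldots,(u_j,v_j)$. We have
$\varepsilon(u_i)=v_i$ for $i\le j$, and $\alpha(v_i)=u_{i+1}$ for $i<j$. Also
$u_0\notin\ran(\alpha)$ and $v_j\notin\dom(\alpha)$. So $u_0,\ldots,u_j$ is a
maximal $\varepsilon\alpha$-path with $j$ edges, and \eqref{eq:Phi} maps $u_0$ to
$v_j$.
\end{proof}

\subsection{Two-way systems}
Let $Z$ be a finite set and $T$ a power of two. A \emph{port} is a triple
$(i,\rt,z)$ or $(i,\lt,z)$ with $0\le i\le T$ and $z\in Z$. An interval
$I=[i,j]$ with $0\le i<j\le T$ has
\[
\text{\emph{entry ports} }(i,\rt,z),\ (j,\lt,z)
\qquad\text{and \emph{exit ports} }(j,\rt,z),\ (i,\lt,z).
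\]
A \emph{two-way system} consists of partial injective maps $\rho_i$, for $i<T$,
from the entry ports to the exit ports of $[i,i+1]$. The $\rho_i$ have pairwise
disjoint domains and pairwise disjoint ranges, so their union is a partial
injection on the set of ports.

A \emph{crossing} of $I=[i,j]$ is a path in $\rho_i\cup\cdots\cup\rho_{j-1}$ from
an entry port of $I$ to an exit port of $I$. Its \emph{length} is its number of
edges, which is at least $1$. A crossing is determined by its first port and also
by its last port. So the end pairs of the crossings of $I$ form a partial
injection $\tau_I$.

We only consider \emph{dyadic} intervals, those of the form $[u2^g,(u+1)2^g]$.
The two endpoints of such an interval and, if $g>0$, its midpoint are distinct
modulo $3$. We therefore name the port $(i,\delta,z)$ by $(i\bmod3,\delta,z)$,
and regard $\rho_i$ and $\tau_I$ as partial injections on the single set
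\[
X:=[3]\times\{\rt,\lt\}\times Z .
\]
A \emph{constant} is the identity on $B\times Z$ for some
$B\subseteq[3]\times\{\rt,\lt\}$. Examples are $\emptyset$, $\id$, and the
identities $\mathit{in}_I$ and $\mathit{out}_I$ on the entry and exit ports
of~$I$.

\begin{prop}\label{prop:depth}
There is an absolute constant $c$ such that the following holds for every dyadic
interval $I$ of length $2^g$ and every $e\in\N$. There is a formula over $X$ of
depth at most $c(g+e)$, whose leaves are constants and maps $\rho_i$, and whose
value $\tau_{I,e}$ satisfies:
\begin{enumerate}\itemsep=0pt
\item[(a)] $\tau_{I,e}\subseteq\tau_I$;
\item[(b)] $\tau_{I,e}$ contains the end pair of every crossing of $I$ of length
at most $2^e$.
\end{enumerate}
The shape of the formula does not depend on the maps $\rho_i$.
\end{prop}

\begin{proof}
We use induction on $g$. For $I=[i,i+1]$ take the leaf $\rho_i$.

Let $g>0$ and let $I',I''$ be the halves of $I$. Identify $X$ with the set of
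ports at the endpoints and the midpoint of $I$. Then
$\alpha:=\tau_{I'}\cup\tau_{I''}$ is a partial injection on $X$. Give each edge
of $\alpha$ the length of the crossing it stands for as its \emph{weight}. Cut a
crossing of $I$ at its visits to the midpoint. In this way the crossings of $I$
correspond to the $\alpha$-paths from an entry port to an exit port of $I$, and
length corresponds to total weight. These paths are maximal, because entry ports
of $I$ are not in $\ran(\alpha)$ and exit ports of $I$ are not in
$\dom(\alpha)$.

\smallskip\noindent\emph{The formula.}
Put $e_k:=e+1-2^k$, so $e_0=e$. Let $m\ge1$ be least with $e_m<0$. Start with
$\alpha_m:=\emptyset$ and $\varepsilon_m:=\id$. For $k<m$ let
$r_k:=e-e_{k+1}=2^{k+1}-1$ and
\begin{equation}\label{eq:levels}
\alpha_k:=(\tau_{I',e_k}\cup\tau_{I'',e_k})\cup\alpha_{k+1},\qquad
\varepsilon_k:=\Phi_{r_k}(\alpha_k,\varepsilon_{k+1}).
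\end{equation}
Finally, let
\begin{equation}\label{eq:tau}
\tau_{I,e}:=\mathit{in}_I\;\varepsilon_0\;\mathit{out}_I .
\end{equation}
By the induction hypothesis,
$\alpha_m\subseteq\cdots\subseteq\alpha_0\subseteq\alpha$. In particular,
\eqref{eq:union} applies to the unions in \eqref{eq:levels}. Further, $\alpha_k$
contains every edge of $\alpha$ of weight at most $2^{e_k}$. For $k=m$ this holds
because all weights are at least $1$.

\medskip\noindent\emph{Claim.} For $k\le m$ we have
$\varepsilon_k\subseteq\End(\alpha_k)$, and $\varepsilon_k$ contains the end pair
of every maximal $\alpha_k$-path of total weight at most $2^e$.

\medskip\noindent\emph{Proof of the Claim.} For $k=m$ note that
$\End(\emptyset)=\id$. Let $k<m$ and assume the claim for $k+1$. The inclusion is
Lemma~\ref{lem:contract}~(i). Consider a maximal $\alpha_k$-path of total weight
at most $2^e$. Each of its edges outside $\alpha_{k+1}$ has weight greater than
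$2^{e_{k+1}}$, so there are fewer than $2^{r_k}$ of them. Each maximal
$\alpha_{k+1}$-path inside it has total weight at most $2^e$, so its end pair is
in $\varepsilon_{k+1}$. Now apply Lemma~\ref{lem:contract}~(ii).\hfill$\dashv$

\medskip
A pair in $\tau_{I,e}$ is joined by an $\alpha_0$-path from an entry port to an
exit port of $I$. This gives (a). A crossing of length at most $2^e$ corresponds
to an $\alpha$-path whose edges all have weight at most $2^{e_0}$. This is a
maximal $\alpha_0$-path of total weight at most $2^e$, so the claim gives (b).

\smallskip\noindent\emph{The depth.}
By Lemma~\ref{lem:end}, passing from $\varepsilon_k$ to an occurrence of
$\alpha_k$ or $\varepsilon_{k+1}$ takes $O(2^k)$ edges of the formula. Passing
from $\alpha_k$ to one of its three operands takes $O(1)$ edges. A branch from
the root to an occurrence of $\tau_{I',e_l}$ or $\tau_{I'',e_l}$ runs through
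$\varepsilon_0,\ldots,\varepsilon_k$ and then $\alpha_k,\ldots,\alpha_l$, for
some $k\le l<m$. So it has at most $c\cdot2^l$ edges, for a suitable absolute
constant $c$. By the induction hypothesis, every continuation to a leaf has total
length at most
\[
c\cdot2^l+c(g-1+e_l)=c(g+e).
\]
All other branches end in one of the constants $\mathit{in}_I$,
$\mathit{out}_I$, $\alpha_m$, $\varepsilon_m$. For suitable $c$ they have at most
$c\cdot 2^{m-1}$ edges. Since $e_{m-1}\ge0$, this is at most
$c(e+1)\le c(g+e)$.
\end{proof}

\subsection{Walking around a tree}
Let $Z$ be linearly ordered, let $f_0,\ldots,f_{T-1}$ be maps from $Z$ to $Z$,
and let $z_0\in Z$. Put $z_{i+1}:=f_i(z_i)$. Replace $f_0$ by its restriction to
$\{z_0\}$.

We define a two-way system. For $i<T$ and $u\in Z$ let $v_1<\cdots<v_j$ be the
preimages of $u$ under $f_i$, where possibly $j=0$. The map $\rho_i$ sends the
ports in the first of the following rows to those below them:
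\begin{equation}\label{eq:tour}
\begin{array}{ccccc}
(i+1,\lt,u)&(i,\rt,v_1)&\cdots&(i,\rt,v_{j-1})&(i,\rt,v_j)\\[0.5ex]
(i,\lt,v_1)&(i,\lt,v_2)&\cdots&(i,\lt,v_j)&(i+1,\rt,u).
\end{array}
\end{equation}
For $j=0$ this means that $(i+1,\lt,u)$ is sent to $(i+1,\rt,u)$. Different $u$
involve different ports, so $\rho_i$ is a partial injective map.

\begin{lem}\label{lem:tour}
If $2^e\ge2(T+1)|Z|$, then $\tau_{[0,T],e}$ maps $(0,\rt,z_0)$ to $(T,\rt,z_T)$.
\end{lem}

\begin{proof}
We first show by induction on $i\ge1$ that for every $u\ne z_i$ there is a path
from $(i,\lt,u)$ to $(i,\rt,u)$. For $i=1$ it is a single edge, because $u$ has
no preimage under the restricted $f_0$. If $u\ne z_{i+1}$, then all preimages of
$u$ under $f_i$ differ from $z_i$. The edges in \eqref{eq:tour} join their paths
to a path from $(i+1,\lt,u)$ to $(i+1,\rt,u)$.

Now start at $(i,\rt,z_i)$. By \eqref{eq:tour} the walk visits those preimages of
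$z_{i+1}$ that are larger than $z_i$. There are none if $i=0$, and otherwise it
returns from each by the previous paragraph. Then it arrives at
$(i+1,\rt,z_{i+1})$. Hence there is a crossing of $[0,T]$ from $(0,\rt,z_0)$ to
$(T,\rt,z_T)$. It starts outside the range of an injective map, so it repeats no
port. Its length is therefore below $2(T+1)|Z|$, and
Proposition~\ref{prop:depth}~(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $w:=\lceil W/K\rceil$ and $Z:=[Kw]$, so $W\le|Z|\le2W$. Extend all maps of
the program to $Z$ by the identity. Append a step that sends the accepting states
to $0$ and all others to $1$. Then append identity steps until the length is a
power of two $T'\le4T$. An input determines maps $f_0,\ldots,f_{T'-1}$, and it is
accepted if and only if $z_{T'}=0$, where $z_0$ is the start state.

Choose $e=O(\log 2TW)$ as required by Lemma~\ref{lem:tour}, and identify $X$ with
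$[6K]\times[w]$. Let $(a,y)$ and $(b,y')$ be the names of $(0,\rt,z_0)$ and
$(T',\rt,0)$, and let $s:=(a,b,\{1\},(1\,2\,3))$. By Lemma~\ref{lem:tour} and
\eqref{eq:read}, the input is accepted if and only if
$\tau_{[0,T'],e}\langle s\rangle$ maps $(1,y)$ to $(2,y')$.

By Propositions~\ref{prop:depth} and~\ref{prop:program}, this permutation of
$C\times[w]$ is a product of $(2K)^{O(\log2TW)}=(2TW)^{O(\log2K)}$ factors. The
shape of the product does not depend on the input. Each factor depends on at most
one $\rho_i$, hence on at most one $f_i$, hence on at most one input bit.
\end{proof}

\section{Limited recursion with linear bounds}\label{sec:main}

In this section we carry out the construction inside $\E^0$ and prove
Theorem~\ref{thm:main}.

\subsection{Absorbing the parameter}

\begin{lem}\label{lem:iter}
Let $K,k\ge1$. The $k$-iterate of an admissible family of maps $[Kn]\to[Kn]$ is
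admissible.
\end{lem}

\begin{proof}
Let $f_{n,\bar p,t}$ be the family. By Lemma~\ref{lem:adm}~(iii) we can assume
$n\ge6$. Let $\nu$ be the number of binary digits of $n$, so $n<2^\nu\le n^2$.
Put
\[
w:=\lfloor n/6\rfloor,\qquad Z:=[12Kw],\qquad T:=2^{k\nu},\qquad
e:=(k+1)\nu+K+3 .
\]
Then $Kn\le|Z|\le2Kn$, $n^k\le T\le n^{2k}$ and $2^e\ge2(T+1)|Z|$. For $i<T$ let
$f_i:Z\to Z$ agree with $f_{n,\bar p,i}$ on $[Kn]$ if $i<n^k$, and let it be the
identity in all other cases. Treat the start value $z_0\in[Kn]$ as one more side
argument, and form the two-way system \eqref{eq:tour}. Using division by $w$,
identify $X$ with $[L]\times[w]$, where $L:=72K$.

The formula for $\tau_{[0,T],e}$ has depth at most $D:=c(k\nu+e)=O(\nu)$. Here
and below, constants may depend on $K$ and $k$. Fix a selector $s$.
Proposition~\ref{prop:program} writes $\tau_{[0,T],e}\langle s\rangle$ as a
product of $\ell^D$ permutations of $C\times[w]$. We have $\ell^D\le n^{k'}$ for
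a constant $k'$. Identify $C\times[w]$ with $[6w]\subseteq[n]$. Let
$g_{n,\bar p,z_0,t}:[n]\to[n]$ be the factor with index $t$, extended by the
identity. Let it be the identity if $t\ge\ell^D$ or $z_0\ge Kn$.

\medskip\noindent\emph{Claim.} The family $g_{n,\bar p,z_0,t}$ is admissible.

\medskip\noindent\emph{Proof of the Claim.}
A factor is described by a selector together with either a constant or the index
$i$ of a leaf $\rho_i$. This description depends only on $n$ and $t$. We show
that it can be computed from them in space $O(\log\nu)$.

The formula is built by \eqref{eq:union}, \eqref{eq:A}, \eqref{eq:Phi},
\eqref{eq:levels}, \eqref{eq:tau}, the equation
$\End_r(\alpha)=A_0\,\neg\alpha$, and repeated squaring. So each subformula is
specified by a dyadic interval $I$ and a \emph{label}. The label consists of the
logarithm of the length of $I$, the current budget, the index in
\eqref{eq:levels}, the index in \eqref{eq:A} or of the squaring, and one of
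finitely many positions within the right-hand side of an equation. All these
numbers are $O(\nu)$, so a label has $O(\log\nu)$ bits.

The label determines the operation at the node and the labels of its children,
by simple arithmetic in space $O(\log\nu)$. For each child it also determines
whether $I$ is kept or replaced by its left or right half. The position of $I$
matters only at leaves: a leaf $\rho_i$ needs $i$, and the constants
$\mathit{in}_I$ and $\mathit{out}_I$ need the endpoints of $I$ modulo $3$.

Now follow the digits of $t$ as in the proof of Proposition~\ref{prop:program}.
Since $\ell$ is a power of two, they are blocks of binary digits of $t$. Store
only the current label, the current selector, the endpoints of $I$ modulo $3$,
and a pointer into $t$. Whenever a half is chosen, output the corresponding
binary digit. If a leaf $\rho_i$ is reached, the digits output form $i$. This
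computes the description in space $O(\log\nu)$. By Theorem~\ref{thm:nep}, its
graph is $\Delta_0$, and so is the graph of $n\mapsto T$.

By \eqref{eq:tour}, the graph of $\rho_i$ is first-order definable from the graph
of $f_i$, the order of $Z$ and $z_0$. For a leaf $\lambda$, the graph of
$\lambda\langle s'\rangle$ is first-order definable from that of $\lambda$ and
arithmetic. There are finitely many selectors and constants, and all quantifiers
are bounded by a fixed power of $n$. The claim follows from
Lemma~\ref{lem:adm}~(i) and~(ii).\hfill$\dashv$

\medskip
By Lemma~\ref{lem:adm}~(iv), the $k'$-iterate of this family is admissible. It
agrees with $\tau_{[0,T],e}\langle s\rangle$ on $C\times[w]$. This holds for each
of the finitely many selectors $s$. By \eqref{eq:read}, the graph of
$\tau_{[0,T],e}$ is then admissible, as a relation that includes $n,\bar p,z_0$.
By Lemma~\ref{lem:tour}, the $k$-iterate of the given family maps $z_0$ to $u$ if
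and only if $\tau_{[0,T],e}$ maps $(0,\rt,z_0)$ to $(T,\rt,u)$. So it is
admissible too.
\end{proof}

\subsection{The classes $\E^0_*$ and $\E^1_*$}
For a function $f$ and $K\ge1$ let $\Gamma_{f,K}(n,\bar x,y)$ state that all
$x_i$ are below $Kn$ and $f(\bar x)=y$.

\begin{lem}\label{lem:graphs}
If $f\in\E^1$, then $\Gamma_{f,K}$ is admissible for every $K\ge1$.
\end{lem}

\begin{proof}
We use induction on the definition of $f$, for all $K$ at once. For the initial
functions $\Gamma_{f,K}$ is $\Delta_0$. Note that for every $K'$ there is $k$
with $K'n\le n^k$ for all $n\ge2$. So quantifiers bounded by $K'n$ preserve
admissibility.

Let $f(\bar x)=g(h_1(\bar x),\ldots,h_m(\bar x))$. By
Proposition~\ref{prop:facts}~(i) there is $K'$ such that all $h_j(\bar x)$ are
below $K'n$ whenever all $x_i$ are below $Kn$. Then $\Gamma_{f,K}(n,\bar x,y)$ is
equivalent to
\[
\exists y_1,\ldots,y_m{<}K'n\ \Big(\Gamma_{g,K'}(n,\bar y,y)\wedge
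\bigwedge_{j}\Gamma_{h_j,K}(n,\bar x,y_j)\Big).
\]

Let $f$ be obtained by limited recursion with start function $g$ and step
function $h$. Choose $K'\ge K$ such that $f(u,\bar x)<K'n$ whenever $u$ and all
$x_i$ are below $Kn$. Define maps $[K'n]\to[K'n]$, with side arguments $u$ and
$\bar x$, by
\[
F_{n,u,\bar x,t}(z):=\begin{cases}
h(t,z,\bar x)&\text{if $t<u<Kn$, all $x_i<Kn$, and }h(t,z,\bar x)<K'n,\\
z&\text{otherwise.}\end{cases}
\]
This family is admissible because $\Gamma_{h,K'}$ is. Choose $k$ with
$Kn\le n^k$ for all $n\ge2$. By Lemma~\ref{lem:iter}, the $k$-iterate is
admissible. If $u$ and all $x_i$ are below $Kn$, then it maps $g(\bar x)$ to
$f(u,\bar x)$. Together with $\Gamma_{g,K}$ this defines $\Gamma_{f,K}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly $\E^0_*\subseteq\E^1_*$. Let $R(x_1,\ldots,x_r)$ be in $\E^1_*$. Apply
Lemma~\ref{lem:graphs} to its characteristic function with $K=1$, and take $d=1$
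in the definition of admissibility. This shows that the relation
\[
R'(n,\bar x)\ :\Longleftrightarrow\ n\ge2\ \wedge\ x_1,\ldots,x_r<n\ \wedge\ R(\bar x)
\]
is in $\E^0_*$. Now $R(\bar x)$ is equivalent to
$\bigvee_{i}R'(x_i+2,\bar x)$. So $R\in\E^0_*$ by
Proposition~\ref{prop:facts}~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:functions}]
The bound is necessary by Proposition~\ref{prop:facts}~(i). Conversely, assume
$f\in\E^1$ and $f(\bar x)\le x_i+c$. The graph of $f$ is in $\E^1_*$, hence in
$\E^0_*$. As $f(\bar x)$ is the least $y\le x_i+c$ with $f(\bar x)=y$,
Proposition~\ref{prop:facts}~(iii) gives $f\in\E^0$.
\end{proof}

\section{The role of the parameter}\label{sec:concl}

\subsection{Uniformity}
In~\cite{cmy}, every slice of the truth problem for $\Delta_0$-formulas is easy,
while the undefinability of truth shows that no single formula decides all slices
for large $n$. By Theorem~\ref{thm:main}, the truth problem for $\E^1$ has the
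same status with respect to $\E^0_*$. Its slices are in $\E^0_*$, and a
diagonalization excludes a single relation for all of them.

\begin{prop}
Let $R_0,R_1,\ldots$ enumerate the unary relations in $\E^1_*$. There is no
$U\in\E^0_*$ such that, for every $j$, $U(j,n)$ and $R_j(n)$ agree for all
sufficiently large $n$.
\end{prop}

\begin{proof}
The function $q(n):=n-\lfloor\sqrt n\rfloor^2$ is in $\E^0$ and takes every value
infinitely often. For $U\in\E^0_*$, the relation $\neg U(q(n),n)$ equals some
$R_j$. It disagrees with $U(j,n)$ whenever $q(n)=j$.
\end{proof}

\subsection{The remaining inclusion}
Of the two questions about $\E^0_*\subseteq\E^1_*\subseteq\E^2_*$, one is left:
is $\E^0_*=\LINSP$? Our method does not answer it. A recursion in $\E^2$ has
values below $n^d$, which corresponds to $K=n^{d-1}$. Then
Theorem~\ref{thm:width} yields programs of length $n^{O(\log n)}$, and these are
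too long for the loop counters of $\E^0$. This leads to a question about
branching programs. Does Theorem~\ref{thm:width} hold with length polynomial in
$T$ and $W$, at least for $K\le\sqrt W$?

\end{document}
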